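# Polylogarithmic Approximation for Local Graph Clustering

Claude

*Autonomous unpublished manuscript*

## Abstract

A local clustering algorithm receives one vertex of an unknown set $S$ of volume at most $k$ and conductance at most $\phi$. It must find a set of small conductance in time governed by $k$, not by the size of the graph. Unless $S$ is assumed to be well connected inside, known algorithms only guarantee conductance about $\sqrt\phi$. Orecchia and Zhu [OZ14] raised the question of whether a polylogarithmic approximation can be achieved locally without such an assumption.

We show that it can. For every fixed $\varepsilon>0$ and most seeds in $S$, our algorithm `LocalCluster` returns a set of volume $O(k)$ and conductance $\phi\cdot(\log k)^{O(1/\varepsilon)}$ in time $k^{1+\varepsilon}(1/\phi)^{O(\log\log(1/\phi))}$. No bound depends on the size of the graph, and nothing is assumed about the inside of $S$.

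The algorithm runs random walks on an augmented graph in which effective conductances approximate minimum cuts. The augmentation is an average of congestion approximators built on the leaves of branching random walks, and it is sampled only where a walk needs it.

## 1 Introduction

The *conductance* of a vertex set $S$ in an undirected, unweighted graph $G=(V,E)$ is

$$\phi(S)\stackrel{\rm def}{=}\frac{|E(S,V-S)|}{\min\{\operatorname{vol}(S),\operatorname{vol}(V-S)\}},\qquad \operatorname{vol}(S)\stackrel{\rm def}{=}\sum_{v\in S}\deg(v).$$

An algorithm that may read the whole graph can minimize conductance within a polylogarithmic factor [LR99, KRV06, ARV09]. Similar guarantees are known for small sets and small cuts [BFK+11, ALLS24].

*Local* algorithms, introduced by Spielman and Teng [ST13], start from a seed in a target set of volume $k$ and conductance $\phi$ and read only a small part of the graph. Those based on random walks inherit the square root of Cheeger's inequality. PageRank and evolving sets give conductance $O(\sqrt{\phi\log k})$ [ACL06, AP09]. Oveis Gharan and Trevisan [OT12] obtain $O(\sqrt{\phi/\varepsilon})$ with output volume $O(k^{1+\varepsilon})$. Recent work has brought the running time of PageRank clustering down to $k^{1+o(1)}$, with the same square root [WY26, CWY26, LXYZ26].

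Better conductance is known under additional hypotheses. One can assume that the target is well connected inside [ZLM13, OZ14, WFH+17], that the graph has further expansion properties [KLL17, CKL17], or that the input is a seed set overlapping the target substantially [OZ14, FWY20]. In particular, Orecchia and Zhu combine PageRank with local flows to obtain $O(\phi)$ when the mixing time inside the target is $O(1/\phi)$. They point out that no local algorithm achieves a polylogarithmic approximation unconditionally, and ask whether the cut-matching game could be localized to give one.

### 1.1 An Unconditional Polylogarithmic Approximation

**Our Contribution.** We give such an algorithm, though not by simulating the game itself.

**Theorem 1** (informal). *Fix $\varepsilon>0$. Let $S$ be any set with $\operatorname{vol}(S)\le k$ and $\phi(S)\le\phi$. From most seeds in $S$,* `LocalCluster` *finds a set $T$ with*

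- $\phi(T)\le(\log k)^{O(1/\varepsilon)}\cdot\phi$, *and*
- $\operatorname{vol}(T)\le4k$,

*in time $k^{1+\varepsilon}\cdot(1/\phi)^{\log\log(1/\phi)+O(1)}$.*

For $\phi\ge k^{-o(1/\log\log k)}$ the running time is $k^{1+\varepsilon+o(1)}$. In the same range, letting $\varepsilon$ tend to zero slowly gives time $k^{1+o(1)}$ and approximation $(\log k)^{h(k)}$, for any prescribed function $h\to\infty$.

**Remark 1.1.** The theorem falls short of the ideal running time $\widetilde O(k)\cdot\mathrm{poly}(1/\phi)$ in two ways: the factor $k^\varepsilon$, and the $\log\log(1/\phi)$ in the exponent. We do not know how to remove either. We also make no claim about the overlap of $T$ with $S$, and we have not optimized the power of $\log k$.

### 1.2 Making Random Walks See Minimum Cuts

A corridor of width $F$ and length $r$ has minimum cut $F$ but effective conductance only $F/r$. Random walks respond to the second quantity, which is the source of the square root. We add weighted edges so that the two quantities nearly agree.

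**Theorem 2** (informal). *Every bounded-degree graph has a weighted augmentation with three properties.*

- *Every cut grows by a factor of at most $\mathrm{polylog}\,k$.*
- *On sets of size at most $k$, minimum cuts of the graph are bounded by $(\log k)^{O(1/\varepsilon)}$ times (regularized) effective conductances of the augmentation.*
- *A random-walk step in the augmentation can be sampled within the time bound of Theorem 1.*

**Techniques.** Call an augmentation $\Gamma$-*tight* if the second property holds with factor $\Gamma$. The graph itself is $O(1/\phi)$-tight. We use random walks on a $\Gamma$-tight augmentation to build one that is roughly $\sqrt\Gamma$-tight, and we repeat this about $\log\log(1/\phi)$ times. Each round has three ingredients.

- *Windows.* We collect the endpoints of many walks from a vertex into a set called a window, and put a shallow congestion approximator on the subgraph it induces. Inside a window, flow can then be routed with little electrical energy. The new augmentation is the expectation of these trees, so windows sampled at different times never have to agree with one another.

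- *Branching.* A step among windows of size $s$ costs about $s$, so $s$ independent walks would cost $s^2$. We generate a window by a branching walk instead. Its few early segments use large windows, and its many late segments use only small ones.

- *A recursive cover.* The late segments may fail to reach some vertices, and these can be exactly the vertices that carry the flow. Our main lemma shows that the missed vertices are covered by smaller windows, at a cost proportional to the energy of the function being covered. The cost therefore grows by a polylogarithmic factor per branching stage, and not by a power of $\Gamma$.

**Earlier Ideas.** Hierarchical congestion approximators are due to Räcke [Räc02]. We use the near-linear time construction of [RST14, Pen16] as a black box; see [HMR25] for a recent improvement. Using one level of a structure to build the next is familiar from global algorithms such as [GRST21, LRW25]. Our way of sampling a window through a given vertex is the spine decomposition of branching processes [LPP95]. Lemma 4.4 is a standard truncation estimate for PageRank, close to those in [KLL17], and Lemma 4.5 is a Littlewood–Paley decomposition.

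**Roadmap.** Section 2 fixes notation, and Section 3 defines the augmentation. Section 4 proves both theorems. Appendix A collects the facts we need about trees and degree reduction. Table 1 lists the main symbols.

## 2 Notation

A query returns the degree of a vertex $u$, or its $i$-th neighbor together with the position of $u$ in that neighbor's list. Arithmetic and random sampling have unit cost. Logarithms are to base 2, and *dyadic* means an integer power of 2.

Except in Section 4.3 and Appendix A.3, $G$ is a multigraph of maximum degree at most $d=33$, and sets are measured by their number of vertices. We write $\partial Y$ for the set of edges leaving $Y$.

Orient the edges arbitrarily. For $e=(u,v)$ let $\nabla f(e)=f(u)-f(v)$, and let $\mathrm{TV}(f)=\sum_e|\nabla f(e)|$. A *flow* is a real function $x$ on edges, and $\operatorname{div}x(u)$ is its net outflow at $u$. Thus $\langle x,\nabla f\rangle=\sum_u f(u)\operatorname{div}x(u)$.

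**Parameters.** Assume that $k$ exceeds a large absolute constant, that $1/k\le\phi\le1/4$, and that $(\log k)^{-1/3}\le\varepsilon\le1$. Put $\lambda=\lceil\log k\rceil$ and $\hat k=2^\lambda$. Let $\Lambda$ be the least dyadic number above $\lambda^c$. Here $c$ is an absolute constant, large enough that $\Lambda$ dominates each of the fixed powers of $\lambda$ arising below.

Let $L=\lceil\log\log(d/\phi)\rceil$. For each *level* $\ell=1,\dots,L+1$ put

$$J_\ell=\big\lceil 4(L+2-\ell)^2/\varepsilon\big\rceil\ge4,\qquad K_\ell=2^{\lceil\lambda/J_\ell\rceil}.$$

Then $\sum_\ell1/J_\ell\le\varepsilon/2$ and $\sum_\ell J_\ell=O(\lambda^{1/3}\log^3\lambda)$. Consequently

$$K_\ell^{J_\ell}\ge\hat k,\qquad \prod_\ell K_\ell\le2^{L+1}\hat k^{\varepsilon/2},\qquad \Lambda^{\sum_\ell J_\ell}=k^{o(\varepsilon)}.\tag{2.1}$$

A *scale* is a dyadic number in $[1,\hat k]$. Let $D$ be the least dyadic number that is at least $d(\lambda^3+1)$. Let $\mathcal T$ be the set of dyadic *times* in $[1/D,1/\phi]$, so $|\mathcal T|\le2\lambda$.

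**Networks.** A *network* $w$ assigns symmetric nonnegative weights to pairs of distinct vertices. The graph $G$ is itself a network. Define the energy and the regularized energy by

$$\mathcal E_w(f)=\sum_{\{u,v\}}w(u,v)\,(f(u)-f(v))^2,\qquad \mathcal E^\phi_w(f)=\mathcal E_w(f)+\phi\|f\|_2^2 .$$

**Definition 2.1** (tight network). *A network $w$ is $(s,\Gamma)$-tight if, for every $f:V\to[0,1]$ with $|\operatorname{supp}f|\le s$, there is a set $Y$ with*

$$\{f=1\}\subseteq Y\subseteq\operatorname{supp}f\qquad\text{and}\qquad|\partial Y|\le\Gamma\,\mathcal E^\phi_w(f).$$

**Walks.** Suppose $w$ has weighted degrees at most $D$, and let $\mathcal L$ be its Laplacian. A *step* is a transition of the symmetric stochastic matrix $Q=I-\mathcal L/D$. The PageRank matrix with mean time $t$ is

$$P_t=(I+t\mathcal L)^{-1}=(1-q)\sum_{n\ge0}q^nQ^n,\qquad q=\frac{tD}{1+tD}.$$

Sampling from $P_t(z,\cdot)$ takes $tD$ steps in expectation.

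For $U\subseteq V$, let $\mathcal L_U$ be the principal submatrix of $\mathcal L$ on $U$. Put $P^U_t=(I+t\mathcal L_U)^{-1}$, extended by zero outside $U$. It is given by the same series with $Q$ restricted to $U$. Hence it is symmetric, and $0\le P_t^U\le P_t$ entrywise.

## 3 Augmenting the Graph with Random Windows

The following lemma describes what we place on each window. It is proved in Appendix A.1.

**Lemma 3.1** (tree network). *For every $X\subseteq V$ with $|X|\le k^4$ there is a random network $w_X$ on $X$ with the following properties.*

1. *Its weighted degrees are at most $d$. Given $u$, one can draw $w_X$ and compute the row $w_X(u,\cdot)$ in time $\Lambda|X|$.*
2. *For every $S\subseteq V$, $\ \mathbb E[\mathcal E_{w_X}(1_S)]\le O(\lambda^4)\cdot|\partial S\cap E(X,X)|$.*
3. *For every function $f$ and every flow $x$ supported on $E(X,X)$ with $\|x\|_\infty\le b$,*
$$\langle x,\nabla f\rangle^2\le O(\lambda)\cdot b\,\|\operatorname{div}x\|_1\,\mathcal E_{w_X}(f).$$

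We define a network $w_{\ell,s}$ for each $0\le\ell\le L$ and each scale $s$, starting from $w_{0,s}=G$. Fix a level $\ell\ge1$ and a scale $s$, and write $J=J_\ell$ and $K=K_\ell$. For $0\le j\le J$ put $\sigma_j=\min\{K^j,s\}$. Also put

$$\mathcal N_0=\{1\},\qquad \mathcal N_j=\{N\text{ dyadic}:K^j\le N\le\Lambda^Js\}\quad(j\ge1).$$

---

**Algorithm 1** $\texttt{Grow}_j(z,N)$, at level $\ell$ and scale $s$

**Input:** a stage $j\le J$, a vertex $z$, and a dyadic budget $1\le N\le\Lambda^Js$, with $N=1$ if $j=0$.
**Output:** a multiset of vertices.

1. If $j=0$, return $\{z\}$.
2. For each $t\in\mathcal T$ and each $N'\in\mathcal N_{j-1}$ with $N'\le N$, repeat $2N/N'$ times independently:
   - sample $y\sim P_t(z,\cdot)$ in the network $w_{\ell-1,\sigma_j}$;
   - call $\texttt{Grow}_{j-1}(y,N')$.
3. Return the multiset union of the results.

---

The shape of the recursion tree is deterministic. There are at most $2\lambda+1$ possible budgets, so the budgets of the children of a call sum to at most $2|\mathcal T|(2\lambda+1)N\le\Lambda N$. Hence the output has size at most $\Lambda^jN$.

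**Definition 3.2** (cores and windows). *An* anchor *is a triple $a=(j,z,N)$ that is a valid input to* `Grow`. *We write $N_a=N$, and call $(\ell,s,j,N)$ the* type *of $a$. The* core *of $a$ is the deterministic set*

$$C_a=\{u:\Pr[u\in\texttt{Grow}_j(z,N)]\ge1/2\}.$$

*The* window *$X_a$ is the multiset union of $4\lambda$ independent runs of $\texttt{Grow}_j(z,N)$. Its size $M_a$ depends only on the type. We let $\mathcal A_{\ell,s}$ be the set of anchors with $j\ge1$ and $M_a>0$.*

By (2.1), $\Lambda^J\le k$. So $|C_a|\le2\Lambda^JN_a\le2^{3\lambda+1}$, and a union bound gives

$$\Pr[C_a\subseteq X_a]\ge\tfrac12,\qquad M_a\le\Lambda^{J+1}N_a\le k^4.\tag{3.1}$$

Over all levels and scales there are at most $\lambda^3$ types.

**Definition 3.3** (augmented network). *Reading each window as a set, let*

$$w_{\ell,s}\stackrel{\rm def}{=}G+\sum_{1\le\ell'\le\ell}\ \sum_{\text{scales }s'\le s}\ \sum_{a\in\mathcal A_{\ell',s'}}\frac{\mathbb E[w_{X_a}]}{M_a}.$$

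These networks are deterministic, and their weights are nondecreasing in both $\ell$ and $s$. We abbreviate their energies to $\mathcal E_{\ell,s}$ and $\mathcal E^\phi_{\ell,s}$. The algorithm never computes them explicitly.

**Lemma 3.4.** *Put $R_0=\Lambda$ and $R_\ell=\Lambda^{3J_\ell}K_\ell R_{\ell-1}/\phi$.*

1. *(windows) For every type of level $\ell\le L+1$ and scale $s$, there is a procedure $\texttt{Sample}(u)$ with expected time $R_\ell s$. It returns an anchor $a$ of that type and a multiset $X$ with probability*
$$\operatorname{mult}_X(u)\cdot\Pr[X_a=X]/M_a,$$
*where $\operatorname{mult}_X(u)$ is the multiplicity of $u$ in $X$.*
2. *(steps) For $\ell\le L$, the network $w_{\ell,s}$ has weighted degrees at most $D$, and a step takes expected time $R_\ell s$.*
3. *(cuts) For $\ell\le L$ and every $S\subseteq V$, $\ \mathcal E_{\ell,s}(1_S)\le\Lambda|\partial S|$.*

### 3.1 Proof of Lemma 3.4

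We induct on $\ell$. The case $\ell=0$ is immediate.

**Sampling a window.** A window consists of the leaf positions of a fixed rooted tree with $M=M_a$ leaves. The position of each child is drawn from that of its parent by a symmetric stochastic matrix.

To run $\texttt{Sample}(u)$, choose a uniformly random leaf and place it at $u$. Draw the positions of its ancestors upwards with the same matrices, and then draw all other positions downwards. The position of the root determines $a$.

By symmetry of the matrices, a configuration with a given marked leaf at $u$ arises with $1/M$ times its probability under the forward process from its root. Summing over the marked leaf gives the stated distribution. As these probabilities sum to one, every type satisfies

$$\sum_{a\text{ of that type}}\frac{\Pr[u\in X_a]}{M_a}\le1\qquad\text{for all }u.\tag{3.2}$$

**Degrees and cuts.** By (3.2) and Lemma 3.1, each type adds at most $d$ to any weighted degree. It adds at most $O(\lambda^4)|\partial S|$ to the energy of $1_S$, because a window containing an edge must contain a fixed endpoint of that edge. Summing over the at most $\lambda^3$ types proves both bounds.

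**Sampling a step.** From $u$, select $G$ or one of the types occurring in $w_{\ell,s}$, each with probability $d/D$. With the remaining probability, stay at $u$.

If $G$ is selected, cross each incident edge with probability $1/d$. If a type is selected, run $\texttt{Sample}(u)$ to get $X$, and stay at $u$ with probability $1-1/\operatorname{mult}_X(u)$. Otherwise move to $v$ with probability $w_X(u,v)/d$. Overall, the probability of moving to $v$ is exactly $w_{\ell,s}(u,v)/D$.

**Running time.** A stage-$j$ node with budget $N$ has at most $4|\mathcal T|N/K^{j-1}$ children. Each of the corresponding tree edges needs at most $D/\phi$ steps in expectation, and each step costs at most $R_{\ell-1}\sigma_j\le R_{\ell-1}K^j$. So the node costs at most $\Lambda NKR_{\ell-1}/\phi$.

At any one stage, the budgets in a window sum to at most $4\lambda\Lambda^JN_a\le\Lambda^{2J+1}s$. Summing over the $J$ stages and adding the time for Lemma 3.1 gives at most $\Lambda^{2J+4}KR_{\ell-1}s/\phi\le R_\ell s$. $\square$

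## 4 Local Clustering Using Tight Networks

The analysis has three steps. First, tightness at level $\ell-1$ yields a partition of unity that is subordinate to the cores at level $\ell$ and has small total variation. Second, such a partition of unity yields better tightness at level $\ell$. Third, a partition of unity on the target set yields a sparse cut.

### 4.1 Covering by Cores

**Lemma 4.1** (cover). *Let $1\le\ell\le L+1$ and $J=J_\ell$. Suppose that $w_{\ell-1,\sigma}$ is $(\sigma,\Gamma)$-tight for every scale $\sigma$. Let $s$ be a scale, and let $f:V\to[0,1]$ have $|\operatorname{supp}f|\le s$. Then there are functions $\psi_a$, for $a\in\mathcal A_{\ell,s}$, such that*

1. $0\le\psi_a\le\Lambda^J/N_a$, *and $\psi_a$ vanishes outside $C_a\cap\operatorname{supp}f$;*
2. $\sum_a\psi_a=1$ *on* $\{f=1\}$;
3. $\sum_a\mathrm{TV}(\psi_a)\le2\Lambda^J\,\Gamma\,\mathcal E^\phi_{\ell-1,s}(f)$.

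The proof is in Section 4.4. The first condition ensures that each window is used with weight not much larger than its weight $1/M_a$ in the network.

### 4.2 Taking the Square Root of the Loss

**Lemma 4.2.** *Let $1\le\ell\le L$ and $\Gamma\ge1$. If $w_{\ell-1,s}$ is $(s,\Gamma)$-tight for every scale $s$, then $w_{\ell,s}$ is $(s,\Lambda^{3J_\ell}\sqrt\Gamma)$-tight for every scale $s$.*

*Proof.* Let $f:V\to[0,1]$ have $|\operatorname{supp}f|\le s$. Write $J=J_\ell$, $\mathcal E=\mathcal E^\phi_{\ell,s}(f)$ and $H=\{f>1/2\}$. Let $F$ be the minimum of $|\partial Y|$ over sets with $\{f=1\}\subseteq Y\subseteq H$. It suffices to bound $F$, and we may assume $F>0$.

By Menger's theorem there are $F$ edge-disjoint paths from $\{f=1\}$ to $V-H$, each lying in $H$ except for its last vertex. Along each path $f$ drops by at least $1/2$. Delete the last edge of every path, and let $x$ be the sum of the unit flows along what remains. Then $x$ is supported inside $H$, with $\|x\|_\infty\le1$ and $\|\operatorname{div}x\|_1\le2F$. Since $w_{\ell,s}\ge G$, Cauchy–Schwarz on the $F$ deleted edges gives

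$$F/2\le\langle x,\nabla f\rangle+\sqrt{F\mathcal E}.\tag{4.1}$$

Apply Lemma 4.1 to $\min\{1,2f\}$. We obtain functions $\psi_a$ that sum to one on $H$, with

$$\tau\stackrel{\rm def}{=}\sum_a\mathrm{TV}(\psi_a)\le8\Lambda^J\Gamma\mathcal E.$$

Split the flow by setting $x^a_e=\min\{\psi_a(u),\psi_a(v)\}\,x_e$ for $e=(u,v)$, and let $x^0=x-\sum_ax^a$.

On an edge inside $H$ we have $|x^0_e|\le\min\{1,\sum_a|\nabla\psi_a(e)|\}$. Hence $\|x^0\|_2^2\le\tau$, and

$$\langle x^0,\nabla f\rangle\le\sqrt{\tau\mathcal E}.\tag{4.2}$$

Each $x^a$ is supported inside $C_a$ and is bounded by $\Lambda^J/N_a$. Moreover $\operatorname{div}x^a$ differs from $\psi_a\operatorname{div}x$ by at most $\mathrm{TV}(\psi_a)$ in $\ell_1$ norm. Therefore

$$\sum_a\|\operatorname{div}x^a\|_1\le2F+\tau .$$

Whenever $C_a\subseteq X_a$, Lemma 3.1(3) applies to $x^a$. Taking expectations and using (3.1),

$$\langle x^a,\nabla f\rangle^2\le O(\lambda)\,\Lambda^{2J+1}\,\|\operatorname{div}x^a\|_1\cdot\frac{\mathbb E[\mathcal E_{w_{X_a}}(f)]}{M_a}.$$

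By Definition 3.3, the last factors sum to at most $\mathcal E$. Cauchy–Schwarz over $a$ now gives

$$\sum_a\langle x^a,\nabla f\rangle\le\sqrt{O(\lambda)\,\Lambda^{2J+1}(2F+\tau)\,\mathcal E}.\tag{4.3}$$

Combining (4.1)–(4.3), we get $F^2\le\Lambda^{2J+2}\max\{F,\tau\}\,\mathcal E$. So either $F\le\Lambda^{2J+2}\mathcal E$ or $F^2\le8\Lambda^{3J+2}\Gamma\mathcal E^2$. In both cases $F\le\Lambda^{3J}\sqrt\Gamma\,\mathcal E$. $\square$

**Theorem 2** (restated). *There is $\Gamma_L=\Lambda^{O(1/\varepsilon)}$ such that, for every scale $s$, the network $w_{L,s}$ is $(s,\Gamma_L)$-tight. It satisfies $\mathcal E_{L,s}(1_S)\le\Lambda|\partial S|$ for all $S$, and a step in it takes expected time at most $s\,k^{\varepsilon}\phi^{-L}$.*

*Proof.* The choice $Y=\{f=1\}$ has $|\partial Y|\le d\|f\|_2^2$. So $G$ is $(s,d/\phi)$-tight. Iterating Lemma 4.2 gives tightness

$$\Gamma_L=(d/\phi)^{2^{-L}}\cdot\Lambda^{3\sum_{\ell=1}^LJ_\ell\,2^{-(L-\ell)}}.$$

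The first factor is at most 2. The exponent of $\Lambda$ is $O\big(\varepsilon^{-1}\sum_{i\ge0}(i+2)^22^{-i}\big)=O(1/\varepsilon)$. The other claims follow from Lemma 3.4 and (2.1). $\square$

### 4.3 The Final Algorithm

We need a routine that finds a small sparse set inside a window. The next lemma, stated for bounded-degree graphs, is proved in Appendix A.2.

**Lemma 4.3.** *Given a nonempty $X$ with $|X|\le k^4$, the procedure $\texttt{Extract}(X)$ runs in time $\Lambda|X|$ and returns a nonempty set $T'\subseteq X$ with $|T'|\le2k$. If $X$ contains a nonempty set $B$ with $|B|\le k$ and $|\partial B|\le\rho|B|$, then $|\partial T'|\le\Lambda\rho|T'|$ with probability at least $1/2$.*

Now let $G$ have arbitrary degrees. Replace each vertex by an expander on its half-edges, called its *cloud*. This gives a graph $G'$ of degree at most $d$, on which all the preceding constructions are run. Appendix A.3 verifies the following facts.

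- The union $S'$ of the clouds of $S$ has $|S'|=\operatorname{vol}(S)$ and $|\partial S'|=|E(S,V-S)|$.
- A set $T'$ in $G'$ can be *rounded* to a set $T$ in $G$ with $\operatorname{vol}(T)\le2|T'|$.
- If $|\partial T'|/|T'|$ is below an absolute constant, then $T$ is nonempty and $|E(T,V-T)|/\operatorname{vol}(T)=O(|\partial T'|/|T'|)$.

---

**Algorithm 2** $\texttt{LocalCluster}(v,k,\phi,\varepsilon)$

**Input:** a seed $v$ of $G$ and parameters $k,\phi,\varepsilon$.
**Output:** a set of small conductance.

1. Let $J=J_{L+1}=\lceil4/\varepsilon\rceil$.
2. Repeat $\Lambda^{2J+3}$ times:
   - choose a uniformly random $u$ in the cloud of $v$;
   - choose a uniformly random type occurring in $\mathcal A_{L+1,\hat k}$, and let $(a,X)\leftarrow\texttt{Sample}(u)$;
   - round $\texttt{Extract}(X)$ to a set in $G$.
3. Among $\{v\}$ and the nonempty sets found, return one of least conductance.

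---

**Theorem 1** (restated). *There is an absolute constant $C$ with the following property. Let $C\le k\le\operatorname{vol}(V)/8$, $\ 1/k\le\phi\le1/4$, and $(\log k)^{-1/3}\le\varepsilon\le1$. Let $S$ satisfy $0<\operatorname{vol}(S)\le k$ and $\phi(S)\le\phi$.*

*Then there is $S^g\subseteq S$ with $\operatorname{vol}(S^g)\ge0.9\operatorname{vol}(S)$ such that, for every $v\in S^g$, with probability at least $0.9$,* `LocalCluster` *returns a set $T$ satisfying*

$$\operatorname{vol}(T)\le4k\qquad\text{and}\qquad\phi(T)\le(\log k)^{C/\varepsilon}\,\phi$$

*in time*

$$k^{1+\varepsilon}\cdot(1/\phi)^{\log\log(1/\phi)+C}.$$

*Proof.* By Theorem 2, $\mathcal E^\phi_{L,\hat k}(1_{S'})\le2\Lambda\phi|S'|$. Apply Lemma 4.1 at level $L+1$ and scale $\hat k$ to $f=1_{S'}$. This gives functions $\psi_a$, supported in $S'$ and summing to one there, with

$$\sum_a\mathrm{TV}(\psi_a)\le\frac{\rho|S'|}{100},\qquad\text{where }\rho\stackrel{\rm def}{=}400\,\Lambda^{J+1}\Gamma_L\,\phi=\Lambda^{O(1/\varepsilon)}\phi .$$

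Consider the level sets $B_{a,y}=\{\psi_a>y\}\subseteq C_a\cap S'$ for $0<y<\Lambda^J/N_a$. Call one *bad* if $|\partial B_{a,y}|>\rho|B_{a,y}|$. The co-area formula says that $\int|\partial B_{a,y}|\,dy=\mathrm{TV}(\psi_a)$, so

$$\sum_a\int_{\text{bad}}|B_{a,y}|\,dy\le|S'|/100.$$

For each $u\in S'$, the level sets containing $u$ have total measure $\sum_a\psi_a(u)=1$. Call $u$ *good* if the bad ones have measure at most $1/2$. By Markov's inequality, at least 98% of $S'$ is good. Let $S^g$ consist of the vertices of $S$ at least half of whose cloud is good. Then $\operatorname{vol}(S^g)\ge0.96\operatorname{vol}(S)$.

Fix a good $u$. Let $\mathcal A_u$ be the set of anchors having a level set that contains $u$ and is not bad. Then $\sum_{a\in\mathcal A_u}\Lambda^J/N_a\ge1/2$. By Lemma 3.4(1) and (3.1), an iteration that chooses $u$ returns some $a\in\mathcal A_u$ together with $X\supseteq C_a$ with probability at least

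$$\frac1{\lambda^3}\sum_{a\in\mathcal A_u}\frac1{2M_a}\ge\frac1{4\lambda^3\Lambda^{2J+1}}\ge\Lambda^{-2J-2}.$$

In that event Lemma 4.3 applies with ratio $\rho$. So for $v\in S^g$, each iteration finds $T'$ with $|\partial T'|\le\Lambda\rho|T'|$ with probability at least $\Lambda^{-2J-2}/4$. Some iteration does so with probability at least $0.99$.

Rounding this $T'$ gives volume at most $4k\le\operatorname{vol}(V)/2$ and conductance $O(\Lambda\rho)$. If $\Lambda\rho$ is too large for the rounding guarantee to apply, then $\{v\}$ already has conductance $O(\Lambda\rho)$. This proves the bounds on $T$.

By Lemma 3.4 and (2.1), the expected running time is

$$O\big(\Lambda^{2J+3}R_{L+1}\hat k\big)\le k^{1+\varepsilon/2+o(\varepsilon)}\,\phi^{-(L+1)}.$$

Since $L=\log\log(1/\phi)+O(1)$, Markov's inequality completes the proof. $\square$

### 4.4 Proof of Lemma 4.1

We first record two facts about PageRank. In both, $w$ is any network with weighted degrees at most $D$. The first says that the levels of a PageRank vector have small energy.

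**Lemma 4.4.** *Let $z\in U$, $t\in\mathcal T$, $\theta>0$ and $p=P^U_t(z,\cdot)$. Put $g_\theta=\min\{1,(p/\theta-1)_+\}$. Then $g_\theta=1$ on $\{p\ge2\theta\}$, its support $\{p>\theta\}$ has size at most $1/\theta$, and*

$$\mathcal E^\phi_w(g_\theta)\le\frac2{\theta t}.$$

*Proof.* The size bound follows from $\|p\|_1\le1$. The function $g_\theta$ is a nondecreasing, $(1/\theta)$-Lipschitz function of $p$, so $\mathcal E_w(g_\theta)\le\langle g_\theta,\mathcal Lp\rangle/\theta$. It is supported in $U$, where $\mathcal Lp=(1_z-p)/t$. Hence $\mathcal E_w(g_\theta)\le1/(\theta t)$. Finally, $\phi\|g_\theta\|_2^2\le\phi/\theta\le1/(\theta t)$. $\square$

The second says that any function is dominated, where it equals one, by a combination of PageRank vectors. The total weight of the combination is controlled by the energy of the function.

**Lemma 4.5.** *Let $f:V\to[0,1]$ have support $U$. There are functions $h_t:U\to[-1,1]$, for $t\in\mathcal T$, with $\|h_t\|_2^2\le2t\,\mathcal E^\phi_w(f)$, such that every $u$ with $f(u)=1$ satisfies, for some $t\in\mathcal T$,*

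$$\sum_zh_t(z)^2P^U_t(z,u)\ge\frac1{16\lambda^2}.$$

*Proof.* Let $t^*=\max\mathcal T>1/(2\phi)$. Put $h_{t^*}=f$, and put $h_t=(f-P^U_{2t}f)/2$ for $t<t^*$. These functions take values in $[-1,1]$.

The norm bound for $h_{t^*}$ follows from $2t^*\phi>1$. For $t<t^*$, apply the inequality $(y/(1+y))^2\le y$ to the eigenvalues of $2t\mathcal L_U$. This gives $\|f-P^U_{2t}f\|_2^2\le2t\,\mathcal E_w(f)$.

The resolvent identity gives $P^U_th_t=P^U_tf-P^U_{2t}f$ for $t<t^*$. Therefore $\sum_tP^U_th_t=P^U_{1/D}f$. At a vertex $u$ with $f(u)=1$, the right side is at least $P^U_{1/D}(u,u)\ge1/2$. So $(P^U_th_t)(u)\ge1/(4\lambda)$ for some $t$. The claim follows by Cauchy–Schwarz, since $P^U_t$ is symmetric and substochastic. $\square$

Now fix $\ell$, $s$ and $\Gamma$ as in Lemma 4.1, and write $K=K_\ell$.

A *$j$-family in $U$* is a collection of functions $\psi_a$, indexed by the anchors in $\mathcal A_{\ell,s}$ of stage at most $j$, with

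$$0\le\psi_a\le\frac{\Lambda^j}{N_a}\,1_{C_a\cap U}.$$

Its *cost* is $\sum_a\mathrm{TV}(\psi_a)$. It *covers* $u$ if $\sum_a\psi_a(u)\ge1$.

A vertex $u$ is *$j$-spread in $U$* if there is $N\in\mathcal N_j$ with $N\le\Lambda^j|U|$ such that

$$\big|\{z\in U:u\in C_{(j,z,N)}\}\big|\ge N/\Lambda^j .$$

Informally, a spread vertex can be reached from many points of $U$, so a few samples at the next stage suffice to reach it.

**Claim 4.6.** *Let $0\le j\le J$, and let $f:V\to[0,1]$ have support $U$ with $|U|\le s$. There is a $j$-family in $U$ of cost at most $\Lambda^j\,\Gamma\,\mathcal E^\phi_{\ell-1,\sigma_j}(f)$ such that every $u$ with $f(u)=1$ is either covered or $j$-spread in $U$. If $j=J$, every such $u$ is covered.*

*Proof.* For $j=0$, take the empty family. Every $u\in U$ is $0$-spread, since $C_{(0,u,1)}=\{u\}$.

Let $j\ge1$ and $U\ne\varnothing$, and work in the network $w=w_{\ell-1,\sigma_j}$. Take the functions $h_t$ from Lemma 4.5. Let $\Theta$ be the set of dyadic numbers in $[1/(\Lambda|U|),1/4]$, so $|\Theta|\le2\lambda$. For $\theta\in\Theta$ put

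$$N_\theta=\Lambda^{j-1}/\theta\le\Lambda^j|U|.$$

Call $\theta$ *large* if $\min\{1/\theta,|U|\}\le K^j$. If $\theta$ is not large, then $N_\theta>K^j$, and so $N_\theta\in\mathcal N_j$. When $j=J$ every $\theta$ is large, by (2.1).

**One level of one PageRank vector.** Fix $(t,z,\theta)\in\mathcal T\times U\times\Theta$, and let $p=P^U_t(z,\cdot)$. Apply the induction hypothesis to the function $g_\theta$ of Lemma 4.4, whose support is $U'=\{p>\theta\}$. Since $w_{\ell-1,\sigma_{j-1}}\le w$, we obtain a $(j-1)$-family $(\chi_a)$ in $U'$ of cost at most $2\Lambda^{j-1}\Gamma/(\theta t)$. Write $\chi=\sum_a\chi_a$. We show that

$$p(u)\ge2\theta\ \text{ and }\ \chi(u)<1\quad\Longrightarrow\quad u\in C_{(j,z,N_\theta)}.\tag{4.4}$$

Such a vertex $u$ has $g_\theta(u)=1$ and is not covered, so it is $(j-1)$-spread in $U'$. Let $N'\in\mathcal N_{j-1}$ witness this. Then $N'\le\Lambda^{j-1}|U'|\le N_\theta$. Hence $\texttt{Grow}_j(z,N_\theta)$ makes $2N_\theta/N'$ independent trials for the pair $(t,N')$.

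At least $N'/\Lambda^{j-1}$ vertices $y\in U'$ satisfy $u\in C_{(j-1,y,N')}$, and each of them has $P_t(z,y)\ge p(y)>\theta$. So each trial outputs $u$ with probability at least

$$\theta\cdot\frac{N'}{\Lambda^{j-1}}\cdot\frac12=\frac{N'}{2N_\theta}.$$

All trials fail with probability at most $1/e$. This proves (4.4).

We now define the *local family* of the triple $(t,z,\theta)$. If $\theta$ is not large, it is just $(\chi_a)$.

If $\theta$ is large, the support of $g_{2\theta}$ has size at most $\min\{K^j,s\}=\sigma_j$. Tightness of $w$ and Lemma 4.4 then give a set $Y$ with

$$\{p\ge4\theta\}\subseteq Y\subseteq\{p>2\theta\},\qquad|\partial Y|\le\Gamma/(\theta t).$$

The local family consists of $(\chi_a)$ together with the function $1_Y\cdot(1-\chi)_+$, assigned to the anchor $(j,z,N_\theta)$. By (4.4), this function is supported in the core of that anchor. Its total variation is at most $|\partial Y|+\mathrm{TV}(\chi)$. So when $\theta$ is large, the local family covers all of $\{p\ge4\theta\}$.

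In both cases, the local family has cost at most $5\Lambda^{j-1}\Gamma/(\theta t)$.

**Summing the local families.** Let $W=2^{10}\lambda^3$. Multiply the local family of $(t,z,\theta)$ by the weight $W\theta\,h_t(z)^2$, and sum over all triples. Call the result $(\psi_a)$. By Lemma 4.5, its cost is at most

$$5W|\Theta|\,\Lambda^{j-1}\Gamma\sum_t\frac{\|h_t\|_2^2}{t}\ \le\ 10W|\Theta||\mathcal T|\,\Lambda^{j-1}\Gamma\,\mathcal E^\phi_w(f)\ \le\ \Lambda^j\,\Gamma\,\mathcal E^\phi_w(f).$$

Next we check that it is a $j$-family. A stage-$j$ anchor determines $z$ and $\theta$, so its function is at most $|\mathcal T|W\theta\le\Lambda^j/N_\theta$.

For an anchor $a$ of lower stage, a triple contributes at a vertex $u$ only if $P^U_t(z,u)>\theta$. These triples have total weight at most

$$W\sum_t\sum_z\ \sum_{\theta<P^U_t(z,u)}\theta\ \le\ 2W|\mathcal T|\ \le\ \Lambda .$$

Each local family has $\chi_a\le\Lambda^{j-1}/N_a$, so $\psi_a\le\Lambda^j/N_a$ as required.

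**Covered or spread.** Let $f(u)=1$, and take the time $t$ given by Lemma 4.5. The terms with $P^U_t(z,u)<8/(\Lambda|U|)$ contribute at most $8/\Lambda\le1/(32\lambda^2)$ to the sum in that lemma. Every other term has $4\theta\le P^U_t(z,u)<8\theta$ for some $\theta\in\Theta$. By averaging over $\Theta$, there is a $\theta$ for which the set $Z=\{z:P^U_t(z,u)\ge4\theta\}$ satisfies

$$\sum_{z\in Z}W\theta\,h_t(z)^2\ \ge\ \frac{W}{8\cdot2\lambda\cdot32\lambda^2}=2 .$$

If $\theta$ is large, the local family of $(t,z,\theta)$ covers $u$ for every $z\in Z$. Hence $u$ is covered by $(\psi_a)$. This settles the case $j=J$ in particular.

Suppose that $\theta$ is not large and that $u$ is not covered. Then the $z\in Z$ whose local families fail to cover $u$ have total weight more than one. Each has weight at most $W\theta$, so their number is at least

$$\frac1{W\theta}=\frac{N_\theta}{W\Lambda^{j-1}}\ge\frac{N_\theta}{\Lambda^j}.$$

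By (4.4), each of them has $u\in C_{(j,z,N_\theta)}$. Since $N_\theta\in\mathcal N_j$ and $N_\theta\le\Lambda^j|U|$, the vertex $u$ is $j$-spread in $U$. $\square$

To finish the proof of Lemma 4.1, take $j=J$ in Claim 4.6, so that $\sigma_J=s$. Divide every $\psi_a$ by $m=\max\{1,\sum_a\psi_a\}$. Conditions 1 and 2 of the lemma then hold. For an edge $uv$ with $m(u)\le m(v)$,

$$\sum_a\Big|\frac{\psi_a(u)}{m(u)}-\frac{\psi_a(v)}{m(v)}\Big|\ \le\ \sum_a|\psi_a(u)-\psi_a(v)|+\big(m(v)-m(u)\big)\ \le\ 2\sum_a|\psi_a(u)-\psi_a(v)| .$$

So the cost at most doubles, which is condition 3. $\square$

| Notation | Explanation |
|---|---|
| $\lambda,\ \Lambda$ | $\lceil\log k\rceil$, and a fixed large power of it. |
| $L$ | The number of rounds of augmentation. |
| $J_\ell,\ K_\ell$ | The number of branching stages at level $\ell$, and the ratio between their scales. |
| $w_{\ell,s}$ | The augmented network at level $\ell$ and scale $s$. |
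| $a,\ N_a,\ C_a,\ X_a,\ M_a$ | An anchor, its budget, its core, its window, and the window's size. |
| $\Gamma$ | The tightness of a network (Definition 2.1). |

Table 1: Main symbols.

# Appendix

## A Preliminaries on Trees and Degree Reduction

### A.1 Congestion Approximators and the Proof of Lemma 3.1

**Theorem A.1** ([RST14, Pen16]; see also [LNPS23, Theorem 3.2]). *Given a connected graph with $n\ge2$ vertices and $m$ edges, one can compute in time $m\cdot\mathrm{polylog}\,n$ a laminar family of vertex sets in which each vertex lies in $O(\log n)$ sets. With probability at least $1-1/n$, the following holds. Every demand $\delta$ of total zero with $|\delta(C)|\le|\partial C|$ for all members $C$ is the divergence of a flow $x$ with $\|x\|_\infty=O(\log^4n)$.*

We add the singletons and the whole vertex set to the family. If a run exceeds the time or depth bound, we keep only these added sets. So only the routing property can fail.

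Apply the theorem separately to each component $Z$ of $G[X]$ with $|Z|\ge2$. Form the tree of the laminar family, and give the edge from $C\ne Z$ to its parent the weight $c(C)=|E(C,Z-C)|\ge1$.

Let $w_X$ be the Schur complement of these trees onto their leaves. Equivalently, $\mathcal E_{w_X}(f)$ is the least tree energy of any extension of $f$ to the internal nodes.

**Property 1.** The weight $w_X(u,v)$ equals $c(\{u\})\le d$ times the probability that the tree walk started at the parent of $u$ first reaches a leaf at $v$. These probabilities are obtained by solving one linear system on a tree, which takes linear time.

**Property 2.** Let $\kappa=|E(S\cap Z,Z-S)|$. If $\kappa=0$, then $1_S$ is constant on $Z$ and has energy zero there. Otherwise, let $F$ be the minimum weight of a tree cut separating the leaves $S\cap Z$ from the leaves $Z-S$. The energy of $1_S$ on $Z$ is at most $F$.

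There is a tree flow of value $F$ between these two sets of leaves, and its demand satisfies $|\delta(C)|\le c(C)$ for all $C$. If the routing property holds, this demand can be routed across the $\kappa$ cut edges, so

$$F\le O(\lambda^4)\,\kappa.\tag{A.1}$$

The routing property fails with probability at most $1/|Z|$, and $F\le d|Z|$ always. So failures add at most $d\le d\kappa$ to the expectation. Summing over the components proves the property.

**Property 3.** Let $\delta=\operatorname{div}x$. Then $\delta(Z)=0$ for each component $Z$, and $|\delta(C)|\le b\,c(C)$ for every other tree node $C$. Extend $f$ to the trees with minimum energy. Then

$$\langle x,\nabla f\rangle=\sum_C\delta(C)\,\big(f(C)-f(\mathrm{parent}(C))\big).$$

By Cauchy–Schwarz, the square of this sum is at most $\mathcal E_{w_X}(f)\sum_C\delta(C)^2/c(C)$. Since each vertex lies in $O(\lambda)$ sets,

$$\sum_C\frac{\delta(C)^2}{c(C)}\le b\sum_C|\delta(C)|\le O(\lambda)\,b\,\|\delta\|_1.\qquad\square$$

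### A.2 Proof of Lemma 4.3

The parts of $B$ in different components of $G[X]$ have no edges between them. One of these parts therefore has ratio at most $\rho$. So we may assume that $B$ lies in a single component $Z$. The procedure examines every component, and the case $|Z|=1$ is trivial.

Build the tree of Appendix A.1 on $Z$. Given a $0/1$ labeling of its nodes, let $T'$ be the set of leaves labeled 1. Define the cost of the labeling as the weight of the tree edges with differently labeled ends, plus $|E(T',V-X)|$.

This cost is at least $|\partial T'|$, because every edge from $T'$ to $Z-T'$ leaves some set $C$ whose parent edge is counted. By (A.1), with probability at least $1/2$ there is a labeling with $T'=B$ and cost $O(\lambda^4)|\partial B|$.

Make the tree binary by adding edges that may not be cut. Its height is then $h=O(\lambda^2)$. Group the positive sizes into geometric classes of ratio $1+1/(2h)$, and let size zero be a class of its own.

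Process the tree bottom-up. At each node, combine all pairs of labelings retained for its children. Retain the cheapest result for each label of the node and each size class. This takes time $|X|\lambda^{O(1)}$.

By induction on the height, for every labeling there is a retained one of no greater cost whose size is within a factor $(1+1/(2h))^h<2$. Among the retained labelings with $0<|T'|\le2k$, over all components, return the one that minimizes cost divided by size. (If there is none, return any vertex of $X$.) With probability at least $1/2$ its ratio is $O(\lambda^4)\rho\le\Lambda\rho$. $\square$

### A.3 Reduction to Bounded Degree

For a vertex of degree $\Delta$, take the 8-regular Gabber–Galil expander [GG81] on $\lceil\sqrt\Delta\rceil^2\le4\Delta$ vertices. Identify vertices whose indices agree modulo $\Delta$, and discard loops. The resulting cloud has degree at most 32. For an absolute constant $\gamma>0$, every subset $A$ of the cloud has at least $\gamma\min\{|A|,\Delta-|A|\}$ outgoing edges within it.

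Identify the cloud with the half-edges at the vertex, and join the two halves of every edge of $G$. This defines $G'$, whose neighbors can be computed with $O(1)$ queries and arithmetic operations. The statements about $S'$ in Section 4.3 are immediate.

To round $T'$, let $T$ consist of the vertices with more than half of their cloud in $T'$. Then $\operatorname{vol}(T)\le2|T'|$. By the expansion of the clouds, the union of the clouds of $T$ differs from $T'$ in at most $|\partial T'|/\gamma$ half-edges. Therefore

$$|E(T,V-T)|\le(1+1/\gamma)\,|\partial T'|,\qquad\operatorname{vol}(T)\ge|T'|-|\partial T'|/\gamma .$$

If $|\partial T'|\le\gamma|T'|/2$, then $\operatorname{vol}(T)\ge|T'|/2$, and the claimed ratio follows. $\square$
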